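\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{hypo}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hE}{\widehat{\mathbb{E}}}
\newcommand{\hP}{\widehat{\mathbb{P}}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title[The scaling limit of evolving sets]{The stochastic renormalized curvature flow as a scaling limit, and a shape theorem for evolving sets}
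\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the scaling limit of the evolving set process of Morris and Peres, and of its volume-biased version, for every centered random walk with finite variance in $\RR^d$. The limit is a flow of sets, defined for all times and all initial sets of finite volume, and its volume-biased version is intertwined with the Brownian motion. For isotropic steps this version is the stochastic renormalized curvature flow (SRCF), continued beyond its singularities. For other steps the limit remembers more than the covariance: its noise depends on the normal direction, through the quantile functions of the projections of the step. We then prove a shape theorem. For aperiodic walks on $\ZZ^d$ and spread out walks on $\RR^d$, the rescaled volume-biased set converges from any bounded seed, for instance a single site, to a self-similar process which does not depend on the seed. For isotropic steps this process is a ball with a Bessel radius of dimension $d+2$. For the lazy simple random walk on $\ZZ^2$ it is a random octagon, whose law we compute.

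\noindent MSC2020 primary: 60F17, secondary: 60H15, 53E10, 60J10, 60D05
\end{abstract}

\section{Introduction}

Pitman's ``$2M-X$'' theorem \cite{Pit} was proved by establishing an identity for the simple random walk and letting the mesh go to zero. Both sides of this limit have since been generalized. On the discrete side, Diaconis and Fill \cite{DF} attached set-valued dual chains to Markov chains. Morris and Peres \cite{MP} obtained such a dual by biasing their \textbf{evolving set process} by the volume, and used it to turn isoperimetric inequalities into heat kernel bounds. On the continuous side, Coulibaly-Pasquier and Miclo \cite{CM} discovered that the Brownian motion has a dual which is a domain moving by mean curvature and noise.

Denote by $\nu$ the outer normal, by $\rho$ the sum of the principal curvatures and by $h$ the ratio of perimeter to volume. The \textbf{stochastic curvature flow} (SCF) and the \textbf{stochastic renormalized curvature flow} (SRCF) move the boundary respectively by
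\begin{equation}\label{flows}
(-\rho_t\,dt+\sqrt2\,dB_t)\,\nu_t\qquad\text{and}\qquad((-\rho_t+2h_t)\,dt+\sqrt2\,dB_t)\,\nu_t .
\end{equation}
In \cite{CM,ACM2} they are constructed up to a stopping time which precedes the singularities. Arnaudon, Coulibaly-Pasquier and Miclo \cite{ACM} proved that the planar SRCF lives forever and becomes round, when it starts from a smooth strictly convex set with at least seven axes of symmetry.

To our knowledge, the passage from the discrete dual to the continuous one has not been carried out in dimension two or more. It is the subject of this paper.

\subsection{Motivations and main results}

We address two questions. Is the SRCF the scaling limit of evolving sets, as the Brownian motion is the scaling limit of random walks? And what does an evolving set look like after a long time?

Let $d\ge1$ and let $X$ be a random vector of $\RR^d$, the step of the walk. We always assume:

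\begin{hypo}\label{H1}
$X$ is centered and has a finite invertible covariance matrix $\Sigma$.
\end{hypo}

Let $(U_n)_{n\ge1}$ be independent and uniform on $(0,1)$. Starting from a set $S_0$ of finite volume $|S_0|$, the evolving set is defined by
\begin{equation}\label{ESP}
S_{n+1}:=\{y\in\RR^d:\ \PP_X(y-X\in S_n)>U_{n+1}\},
\end{equation}
where $\PP_X$ and $\EE_X$ refer to $X$ alone. When $X$ takes values in $\ZZ^d$, we identify a lattice set with the union of the unit cubes centered at its points, and \eqref{ESP} is the chain of \cite{MP}. The volume $|S_n|$ is a martingale. The \textbf{volume-biased} law $\hP$ has density $|S_n|/|S_0|$ on $\sigma(U_1,\dots,U_n)$. If $X_0$ is uniform in $S_0$ and $X_1,X_2,\dots$ are independent steps, then
\begin{equation}\label{link}
\hE\Big[\frac1{|S_n|}\int_{S_n}\varphi\Big]=\EE[\varphi(X_0+X_1+\dots+X_n)],
\end{equation}
which is the intertwining of \cite{DF}.

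For a real random variable $Y$, let $Y^*(s):=\inf\{\lambda:\PP(Y>\lambda)\le s\}$, $s\in(0,1)$, be its decreasing rearrangement. Let $\fh$ be the space of centered functions of $L^2(0,1)$, with scalar product $\langle\cdot,\cdot\rangle$, and put
\[
H(p):=(p\cdot X)^*\in\fh,\qquad p\in\RR^d .
\]
One step of \eqref{ESP} moves a half-space with outer normal $\nu$ by $H(\nu)(U)$. Let $W$ be a cylindrical Wiener process on $\fh$, with filtration $(\cF_t)$, and let $\cL:=\frac12\operatorname{div}(\Sigma\nabla)$. The limit will be described by the It\^o equation
\begin{equation}\label{SPDE}
du_t=\cL u_t\,dt+\langle H(-\nabla u_t),dW_t\rangle .
\end{equation}
Let $\cS_0$ be the space of sets of finite volume, modulo null sets, with the distance $|A\sd A'|$. Let $\cS\subset\cS_0$ consist of the sets of positive volume.

\begin{thm}[Invariance principle]\label{T1}
\leavevmode
\begin{enumerate}
\item For $u_0\in H^1(\RR^d)$, Equation \eqref{SPDE} has a unique solution, defined for all times. The solution map extends continuously to $u_0\in L^2(\RR^d)$. If $u_0=\un_A$ with $A\in\cS_0$, then $u_t=\un_{D_t}$, where $(D_t)_{t\ge0}$ is a continuous Markov process in $\cS_0$. Its volume is a martingale, and $\EE\un_{D_t}=e^{t\cL}\un_A$.
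\item Let $S_0$ depend on $\ep$, with $\ep S_0\to A$ in $\cS_0$ as $\ep\to0$. Then $(\ep S_{\lfloor t/\ep^2\rfloor})_{t\ge0}$ converges in law to $(D_t)_{t\ge0}$, locally uniformly in time. If $|A|>0$, the same holds under the volume-biased laws.
\end{enumerate}
\end{thm}

We call $D$ the \textbf{quantile flow} of $X$. Its volume-biased law, again denoted $\hP$, has density $|D_t|/|A|$ on $\cF_t$. Under $\hP$ the flow stays in $\cS$ forever. By (1), it is intertwined with the Brownian motion generated by $\cL$, through the uniform law on $D_t$.

Theorem \ref{T1} starts from macroscopic sets. To start from a microscopic seed we need some irreducibility. Let $X'$ be an independent copy of $X$.

\begin{hypo}\label{H2}
One of the following holds.
\begin{enumerate}
\item[(a)] $X$ takes values in $\ZZ^d$ and the support of $X-X'$ generates $\ZZ^d$. In this case $S_0$ is a lattice set.
\item[(b)] The law of $X-X'$ has a nonzero absolutely continuous part.
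\end{enumerate}
\end{hypo}

\begin{thm}[Shape theorem]\label{T2}
Under Hypothesis \ref{H2} there is a continuous Markov process $(Z_t)_{t>0}$ in $\cS$, unique in law, which has the transitions of the volume-biased quantile flow and is self-similar: $(cZ_{t/c^2})_{t>0}$ has the law of $Z$ for all $c>0$. For every fixed bounded $S_0$ of positive volume, under $\hP$,
\[
(\ep S_{\lfloor t/\ep^2\rfloor})_{t>0}\longrightarrow(Z_t)_{t>0}\qquad\text{as }\ep\to0,
\]
in law and locally uniformly on $(0,\infty)$. The same holds for $(\ep D_{t/\ep^2})_{t>0}$ under $\hP$, for every initial set $A\in\cS$.
\end{thm}

We say that $X$ is \textbf{isotropic} when its law is invariant under $O(d)$. For $d\ge2$, an isotropic step satisfies Hypothesis \ref{H2}(b), since the sum of two independent uniform points of spheres has a density.

\begin{thm}[Isotropic steps]\label{T3}
Assume that $X$ is isotropic and $\Sigma=2\,\mathrm{Id}$. Then, whatever the law of $|X|$, Equation \eqref{SPDE} reads
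\begin{equation}\label{iso}
du_t=\Delta u_t\,dt+\sqrt2\,|\nabla u_t|\,dB_t
\end{equation}
for a real Brownian motion $B$, and the following hold.
\begin{enumerate}
\item Started from a smooth bounded domain, $D$ coincides with the SCF as long as the latter exists. Under $\hP$ it is the SRCF on this time interval.
\item $Z_t$ is the centered ball of radius $R_{2t}$, where $R$ is a Bessel process of dimension $d+2$ started from $0$.
\item If $A\in\cS$ is contained in $B(0,r)$, then $\hP$-a.s.\ there are $r_t\to\infty$ such that $B(0,r_t-2r)\subset D_t\subset B(0,r_t)$ for all $t$, up to null sets.
\end{enumerate}
\end{thm}

For $d=1$, point (2) is Pitman's Bessel-3 process. Point (3) extends the convergence to a disk obtained in \cite{CM,ACM} to all dimensions and all bounded initial sets, for the continued flow.

The identity $H(p)=|p|H(e_1)$ behind \eqref{iso} says that all the one-dimensional projections of $X$ have the same law. It therefore holds only for isotropic steps, and never on a lattice of dimension $d\ge2$. For the lazy simple random walk on $\ZZ^2$, which stays put with probability $1/2$, Equation \eqref{SPDE} is
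\[
du=\tfrac18\Delta u\,dt+\tfrac12\max(|\partial_1u|,|\partial_2u|)\,dB^1+\tfrac12\min(|\partial_1u|,|\partial_2u|)\,dB^2,
\]
with independent Brownian motions $B^1,B^2$. Although $\Sigma$ is a multiple of the identity, the limit shape is not a disk.

\begin{thm}\label{T4}
For the lazy simple random walk on $\ZZ^2$, $Z_1$ is the octagon with vertices $(\pm a,\pm b)$ and $(\pm b,\pm a)$, where $(a,b)$ has density
\begin{equation}\label{oct}
\frac{16}{\pi}\,(a^2+2ab-b^2)\,\big(1+4b(a-b)\big)\,e^{-2(a^2+b^2)},\qquad 0<b<a .
\end{equation}
\end{thm}

Sets converge here in the sense of the volume of the symmetric difference. We make no claim about Hausdorff convergence of the discrete sets, about the smoothness of $D_t$, or about curved spaces.

\subsection{Rearrangements and notations}

We write $(\cdot,\cdot)$ and $\|\cdot\|_2$ for the scalar product and the norm of $L^2(\RR^d)$, and $|p|_\Sigma^2:=p\cdot\Sigma p$. Constants $c,C>0$ depend only on the law of $X$ and may change from line to line.

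Under the Lebesgue measure on $(0,1)$, the function $Y^*$ has the law of $Y$. We have $(Y+a)^*=Y^*+a$ and $(aY)^*=aY^*$ for $a\in\RR$ and $a>0$ respectively. For square integrable variables, the Hardy--Littlewood inequality and its immediate consequence read
\begin{equation}\label{HL}
\int_0^1Y_1^*Y_2^*\ge\EE[Y_1Y_2],\qquad\int_0^1(Y_1^*-Y_2^*)^2\le\EE(Y_1-Y_2)^2 .
\end{equation}
In particular $H$ is positively homogeneous and
\begin{equation}\label{Hlip}
\|H(p)\|_\fh=|p|_\Sigma,\qquad\|H(p)-H(q)\|_\fh\le|p-q|_\Sigma .
\end{equation}

\subsection{Alternative approaches}

With a fixed threshold in place of $U_{n+1}$, the recursion \eqref{ESP} is a threshold dynamics. For Gaussian steps and the threshold $1/2$ it is the scheme of Merriman, Bence and Osher \cite{MBO}, which converges to the mean curvature flow \cite{Eva,BG}. Other thresholds give first order motions on the ballistic scale \cite{GG,IPS}. In an evolving set these first order motions average to zero, and their fluctuations survive on the diffusive scale.

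One could try the pathwise viscosity solutions of Lions and Souganidis \cite{LS}, which cover the level set form of the SCF (see also \cite{GS}). But the approximation theory of Seeger \cite{See} slows down the driving path, so that its discrete quadratic variation vanishes. Here this variation is of order one and contributes to the limit. Moreover $H$ is only Lipschitz and has in general infinitely many components. Classical solutions of direction-dependent stochastic curvature flows were recently constructed by Xu and Zhou \cite{XZ}, but only for a short time.

We work instead in $L^2$, where the It\^o form of the SCF has been used for graphs \cite{ER,DHR}. By \eqref{Hlip}, the noise in \eqref{SPDE} restores exactly the energy that $\cL$ dissipates. The discrete dynamics has the same balance, and together with \eqref{HL} this identifies its limit. The argument is a form of the monotonicity method \cite{KR}, combined with conditioning on the Wiener noise as in \cite{LR}. For the shape theorem we use the square root estimate of \cite{MP} and the lower bound technique of Lasota and Szarek \cite{LSz}. The lower bound comes from a shift of the noise which inflates every set by a fixed convex body.

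\section{The invariance principle}

\subsection{The dynamics acting on functions}

Fix $\ep>0$. Given $u_0\in L^2(\RR^d)$, define
\begin{equation}\label{scheme}
u_{k+1}(y):=\big(u_k(y-\ep X)\big)^*(U_{k+1}),
\end{equation}
where the rearrangement is taken with respect to $X$. If $u_0=\un_{\ep S_0}$, then $u_k=\un_{\ep S_k}$. Put
\[
P_\ep f:=\EE_Xf(\cdot-\ep X),\qquad\zeta_k(y):=\ep^{-1}\big(u_k(y-\ep X)-P_\ep u_k(y)\big)^*\in\fh ,
\]
so that
\begin{equation}\label{Doob}
u_{k+1}(y)=P_\ep u_k(y)+\ep\,\zeta_k(y)(U_{k+1}).
\end{equation}

\begin{lemma}\label{disc}
Let $(u_k)$ and $(v_k)$ satisfy \eqref{scheme} with the same thresholds.
\begin{enumerate}
\item $\|u_k\|_2^2$ is a martingale and $\|u_k-v_k\|_2^2$ is a supermartingale.
\item If $u_0\in H^1$, then $\EE\int\|\zeta_k\|_\fh^2\le\EE\int|\nabla u_k|_\Sigma^2\le\int|\nabla u_0|^2_\Sigma$.
\item For $p\in\RR^d$ and a.e.\ $y$, $\langle\zeta_k(y),H(p)\rangle\ge\ep^{-1}\EE_X[(p\cdot X)\,u_k(y-\ep X)]$.
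\end{enumerate}
\end{lemma}

\begin{proof}
Given the past, $u_{k+1}(y)$ has the law of $u_k(y-\ep X)$. By \eqref{HL}, the conditional expectation of $(u_{k+1}-v_{k+1})^2(y)$ is at most $\EE_X(u_k-v_k)^2(y-\ep X)$. Integration in $y$ gives (1).

The recursion commutes with translations. So for $z\in\RR^d$, by (1),
\[
\EE\|u_k(\cdot+z)-u_k\|_2^2\le\|u_0(\cdot+z)-u_0\|_2^2\le\|z\cdot\nabla u_0\|_2^2 .
\]
Letting $z\to0$ along each line, Fatou's lemma gives $u_k\in H^1$ and $\EE\|z\cdot\nabla u_k\|_2^2\le\|z\cdot\nabla u_0\|_2^2$. This yields the second inequality of (2). For the first one, $\ep^2\|\zeta_k(y)\|_\fh^2$ is the variance of $u_k(y-\ep X)$, hence
\[
\int\|\zeta_k\|_\fh^2\le\ep^{-2}\EE_X\|u_k(\cdot-\ep X)-u_k\|_2^2\le\EE_X\|X\cdot\nabla u_k\|_2^2=\int|\nabla u_k|_\Sigma^2 .
\]
Point (3) is the first inequality of \eqref{HL}, since $X$ is centered.
\end{proof}

\subsection{The limiting equation}

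A solution of \eqref{SPDE} is an adapted process, continuous in $L^2$, which belongs to $L^2(\Omega\times(0,T);H^1)$ for all $T$ and satisfies the equation in $H^{-1}$.

We recall It\^o's formula in this setting \cite{KR}. Suppose that $u_0\in L^2$ and $du=(\cL u+f)\,dt+\langle\zeta,dW\rangle$, where $u,f,\zeta$ are adapted and a.s.\ square integrable in time, with values in $H^1$, $L^2$ and $L^2(\RR^d;\fh)$ respectively. Then $u$ has a version which is continuous in $L^2$, and up to a local martingale
\begin{equation}\label{Ito}
d\|u\|_2^2=\int\big(\|\zeta\|_\fh^2-|\nabla u|_\Sigma^2+2uf\big)\,dy\,dt .
\end{equation}
The same formula holds for $\|u^+\|_2^2$, with the integral restricted to $\{u>0\}$, see \cite{Kry}.

From \eqref{Hlip} and \eqref{Ito} we get:

\begin{lemma}\label{uniq}
If $u$ and $v$ are solutions of \eqref{SPDE}, then $\|u_t\|_2^2$ is a local martingale and $\|u_t-v_t\|_2^2$ is a supermartingale. In particular a solution is determined by its initial value.
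\end{lemma}

\subsection{Convergence for regular initial data}

For $g\in\fh$ put
\[
W^\ep_t(g):=\ep\sum_{k\le t/\ep^2}g(U_k).
\]
Fix a sequence $\ep\to0$. Apply the theorems of Donsker and Skorokhod to an orthonormal basis of $\fh$, and then Doob's inequality. We can thus realize $W$ and one sequence of thresholds for each $\ep$ on a single probability space, so that
\begin{equation}\label{coupl}
\sup_{t\le T}|W^\ep_t(g)-W_t(g)|\to0\quad\text{in probability, for all }g\in\fh,\ T>0 .
\end{equation}
We do not need this coupling to respect the filtrations. Write $u^\ep_t$ and $\zeta_t^\ep$ for $u_k$ and $\zeta_k$ with $k=\lfloor t/\ep^2\rfloor$.

\begin{proposition}\label{fixed}
For $u_0\in H^1$, Equation \eqref{SPDE} has a solution $u$ adapted to $W$. Under \eqref{coupl}, $\EE\|u^\ep_t-u_t\|_2^2\to0$ for all $t$.
\end{proposition}

\begin{proof}
Fix $T$. By Lemma \ref{disc}, the processes $u^\ep$ and $\zeta^\ep$ are bounded in $L^2(\Omega\times(0,T);H^1)$ and $L^2(\Omega\times(0,T)\times\RR^d;\fh)$. Along a subsequence, their conditional expectations given $\cF_T$ converge weakly to some $u$ and $\zeta$.

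\emph{Step 1: $u$ and $\zeta$ are adapted.} Let $g:[0,T]\to\fh$ be a step function whose values are bounded functions, and set
\[
\cE^\ep_t:=\prod_{k\le t/\ep^2}\big(1+\ep\,g_{(k-1)\ep^2}(U_k)\big),\qquad
\cE_t:=\exp\Big(\int_0^t\langle g,dW\rangle-\frac12\int_0^t\|g\|^2_\fh\,ds\Big).
\]
Expanding the logarithm and using \eqref{coupl} and the law of large numbers, we get $\cE_t^\ep\to\cE_t$ in probability. The martingales $\cE^\ep$ are bounded in $L^4$. So the convergence holds in $L^2(\Omega)$ for each $t$, and in $L^2(\Omega\times(0,T))$. Countably many of the variables $\cE_T$ form a total family in $L^2(\cF_T)$.

For $\varphi\in C_c^\infty$ we have $\EE[(u_t^\ep,\varphi)(\cE^\ep_T-\cE^\ep_t)]=0$. Integrating against a bounded function of $t$ and passing to the limit, we find for a.e.\ $t$
\[
\EE[(u_t,\varphi)\cE_T]=\EE[(u_t,\varphi)\cE_t]=\EE\big[\EE[(u_t,\varphi)|\cF_t]\,\cE_T\big].
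\]
Hence $u_t$ is $\cF_t$-measurable for a.e.\ $t$. The same argument applies to $\zeta$.

\emph{Step 2: the linear equation.} Put $\cL_\ep\varphi:=\ep^{-2}(\EE_X\varphi(\cdot+\ep X)-\varphi)$. By Taylor's formula and dominated convergence, $\cL_\ep\varphi\to\cL\varphi$ in $L^2$. From \eqref{Doob}, when $t$ is a multiple of $\ep^2$,
\[
\EE[(u^\ep_t,\varphi)\cE^\ep_t]=(u_0,\varphi)+\EE\int_0^t\cE_s^\ep\Big((u_s^\ep,\cL_\ep\varphi)+\big(\langle\zeta^\ep_s,g_{\ep^2\lfloor s/\ep^2\rfloor}\rangle,\varphi\big)\Big)ds .
\]
Define the $H^{-1}$-valued process
\[
v_t:=u_0+\int_0^t\cL u_s\,ds+\int_0^t\langle\zeta_s,dW_s\rangle .
\]
By the product rule, the right-hand side above converges to $\EE[(v_t,\varphi)\cE_t]$. So for every $t\le T$,
\begin{equation}\label{weak}
\EE[u_t^\ep|\cF_T]\rightharpoonup v_t\quad\text{weakly in }L^2(\Omega\times\RR^d).
\end{equation}
In particular $v=u$ a.e.\ in $(\omega,t)$, and we take $v$ as our version of $u$.

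\emph{Step 3: an inequality for $\zeta$.} Test Lemma \ref{disc}(3) against $\varphi\ge0$ in $C_c^\infty$. Its right-hand side becomes
\[
\Big(u^\ep_t,\ \ep^{-1}\EE_X\big[(p\cdot X)(\varphi(\cdot+\ep X)-\varphi)\big]\Big),
\]
and the second argument converges in $L^2$ to $p\cdot\Sigma\nabla\varphi$. The inequality is linear in $(u^\ep,\zeta^\ep)$, so it survives conditioning and weak limits:
\[
\langle\zeta,H(p)\rangle\ge-p\cdot\Sigma\nabla u\quad\text{a.e.\ in }(\omega,t,y).
\]
This holds simultaneously for all rational $p$, hence for all $p$. With $p=-\nabla u$ we get $\langle\zeta,H(-\nabla u)\rangle\ge|\nabla u|^2_\Sigma=\|H(-\nabla u)\|_\fh^2$. Therefore
\begin{equation}\label{key}
\|\zeta\|_\fh^2-|\nabla u|_\Sigma^2\ge\|\zeta-H(-\nabla u)\|_\fh^2 .
\end{equation}

\emph{Step 4: energy balance.} We have $\EE\|u_t^\ep\|_2^2=\|u_0\|_2^2$. So \eqref{weak}, \eqref{Ito} and \eqref{key} give
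\[
\|u_0\|_2^2\ \ge\ \EE\|u_t\|_2^2\ \ge\ \|u_0\|_2^2+\EE\int_0^t\!\!\int\|\zeta-H(-\nabla u)\|_\fh^2\,dy\,ds .
\]
Hence $\zeta=H(-\nabla u)$, so that $u$ solves \eqref{SPDE}, and $\EE\|u_t\|_2^2=\|u_0\|_2^2$. Since $u_t$ is $\cF_T$-measurable, \eqref{weak} yields
\[
\EE\|u^\ep_t-u_t\|_2^2=2\|u_0\|_2^2-2\,\EE(u_t^\ep,u_t)\to0 .
\]
By Lemma \ref{uniq}, the limit depends neither on the subsequence nor on $T$.
\end{proof}

Note that the nonnegative local martingale $\|u_t\|_2^2$ has constant expectation, so it is a martingale.

\begin{proposition}\label{unif}
In Proposition \ref{fixed}, $\sup_{t\le T}\|u^\ep_t-u_t\|_2\to0$ in probability.
\end{proposition}

\begin{proof}
We use a theorem of Aldous \cite{Ald}: if martingales are uniformly integrable at each time, and their finite-dimensional laws converge to those of a continuous martingale, then they converge in law in the Skorokhod space. If in addition they converge in probability at each time, the convergence is then locally uniform, in probability.

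This applies to the martingales $\|u_t^\ep\|_2^2$ and
\[
(u_t^\ep,\varphi)-\int_0^{\ep^2\lfloor t/\ep^2\rfloor}(u_s^\ep,\cL_\ep\varphi)\,ds,
\]
which converge in $L^1$ at each time by Proposition \ref{fixed}. The integral converges uniformly in $t\le T$, in $L^1$. So $\|u^\ep_t\|_2^2$ and $(u_t^\ep,\varphi)$ converge uniformly, in probability. Now
\[
\|u_t^\ep-u_t\|_2^2=\|u_t^\ep\|_2^2-\|u_t\|_2^2-2(u_t^\ep-u_t,u_t).
\]
The compact set $\{u_t:t\le T\}$ is covered by finitely many small balls centered in a fixed countable dense subset of $C_c^\infty$. The result follows.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

By Lemmas \ref{disc} and \ref{uniq} and the maximal inequality, both the recursion and the equation satisfy
\[
\EE\|u_t-v_t\|_2^2\le\|u_0-v_0\|_2^2,\qquad\PP\Big(\sup_t\|u_t-v_t\|_2^2>\lambda\Big)\le\frac{\|u_0-v_0\|_2^2}\lambda .
\]
So the solution map extends to $L^2$, with continuous paths. Moreover Propositions \ref{fixed} and \ref{unif} remain true whenever $u_0^\ep\to u_0$ in $L^2$.

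Indicator functions are preserved by \eqref{scheme} and form a closed subset of $L^2$, on which $\|\un_A-\un_{A'}\|_2^2=|A\sd A'|$. This gives the process $D$ and the convergence under $\PP$. The Markov property passes to the limit, because the convergence holds along every convergent sequence of initial sets. The martingale property of $\|u_t\|_2^2$ and the identity $\EE u_t=e^{t\cL}u_0$ extend from $H^1$ by continuity.

Finally $|\ep S_{\lfloor T/\ep^2\rfloor}|\to|D_T|$ in $L^1$, which gives the convergence under $\hP$. A nonnegative martingale stays at $0$ once it has reached $0$, so $\hP$-a.s.\ the volume never vanishes. \hfill$\square$

\medskip
We record three more properties of the flow. Since $H$ is homogeneous, $(cD_{t/c^2})_t$ is the quantile flow started from $cA$. Two flows driven by the same noise satisfy
\begin{equation}\label{contr}
\EE|D_t\sd D'_t|\le|A\sd A'| .
\end{equation}
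Lastly, if $S_n\subset\{x\cdot\nu\le a\}$, then $S_{n+1}\subset\{x\cdot\nu\le a+H(\nu)(U_{n+1})\}$ by \eqref{ESP}. In the limit, a.s.\ and up to null sets,
\begin{equation}\label{half}
A\subset\{x\cdot\nu\le a\}\quad\Longrightarrow\quad D_t\subset\{x\cdot\nu\le a+W_t(H(\nu))\}.
\end{equation}
In particular bounded sets remain bounded.

\section{Long time behavior}

Hypothesis \ref{H2} is in force throughout this section.

\subsection{A priori estimates of geometric quantities}

For $S\in\cS$, assumed to be a lattice set in case (a), put
\[
m_S(z):=|S\sd(S+z)|,\qquad\fp(S):=\tfrac12\,\EE\,m_S(X-X').
\]
The quantity $\fp$ plays the role of the perimeter.

\begin{lemma}\label{perim}
We have
\begin{equation}\label{trans}
m_S(z)\le C(1+|z|)\,\fp(S),\qquad\frac{\fp(S)}{|S|}\ge c\min(1,|S|^{-1/d}).
\end{equation}
If $S_0=S$, then
\begin{equation}\label{root}
\EE|S_1|^{1/2}\le|S|^{1/2}\Big(1-\frac{\fp(S)^2}{8|S|^2}\Big).
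\end{equation}
\end{lemma}

\begin{proof}
The function $m_S$ is even and subadditive, so for the first bound it suffices to consider small $z$. In case (a), each basis vector $e_i$ is an integer combination of points of the support of $X-X'$. Hence $m_S(e_i)\le C\fp(S)$, and $m_S(te_i)=|t|\,m_S(e_i)$ for $|t|\le1$. In case (b), the law of $X-X'$ dominates a multiple of the Lebesgue measure on a set $E$ with $0<|E|<\infty$. For small $z$ we have $|E\cap(E+z)|\ge|E|/2$, and we integrate $m_S(z)\le m_S(y)+m_S(y-z)$ over $y\in E\cap(E+z)$.

For the second bound we argue as in \cite{CSC}. Since $\int|S\cap(S+z)|\,dz=|S|^2$, the average of $m_S$ over the centered ball of volume $2|S|$ is at least $|S|$. So $|S|\le C(1+|S|^{1/d})\,\fp(S)$.

For \eqref{root}, put $q(y):=\PP_X(y-X\in S)$. Then
\[
\fp(S)=\int q(1-q)\,dy=\EE\big[(1-2U_1)|S_1|\big]=\EE\big[(1-2U_1)(|S_1|-|S|)\big].
\]
So $Y:=|S_1|/|S|$ has mean $1$ and $\EE|Y-1|\ge\fp(S)/|S|$. By the Cauchy--Schwarz inequality, $(\EE|Y-1|)^2\le4\,\EE(\sqrt Y-1)^2=8(1-\EE\sqrt Y)$.
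\end{proof}

\begin{lemma}\label{moments}
Let $S_0\subset B(0,r)$ have positive volume and let $\alpha:=8/(d+8)$. For $n\ge C(1+r^2+\log^+(1/|S_0|))$ and $z\in\RR^d$,
\begin{gather}
\hE|S_n|^{-1/2}\le Cn^{-d/4},\label{m1}\\
\hE\Big[\frac1{|S_n|}\int_{S_n}|x|^2dx\Big]\le Cn,\qquad\hE|S_n|^{2/d}\le Cn,\label{m2}\\
\hE\Big[\frac{m_{S_n}(z)}{|S_n|}\Big]\le C\Big(\frac{1+|z|}{\sqrt n}\Big)^{\alpha}.\label{m3}
\end{gather}
\end{lemma}

\begin{proof}
Write $V_n:=|S_n|$, $\fp_n:=\fp(S_n)$ and $y_n:=\hE V_n^{-1/2}=\EE V_n^{1/2}/V_0$. By \eqref{root},
\begin{equation}\label{rec}
y_{n+1}\le y_n-\tfrac18\,\hE\big[V_n^{-1/2}(\fp_n/V_n)^2\big].
\end{equation}
The event $\{V_n^{-1/2}\ge y_n/2\}$ carries at least half of the expectation $y_n$. Together with \eqref{trans}, this gives $y_{n+1}\le y_n-c\,y_n\min(1,y_n^{4/d})$. So $y_n$ decreases geometrically until it is below $1$, after which $y_n^{-4/d}$ increases by at least a constant at each step. This proves \eqref{m1}.

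The first bound of \eqref{m2} is \eqref{link} with $\varphi=|x|^2$. The second follows, since $\int_S|x|^2\ge c|S|^{1+2/d}$.

By \eqref{rec} and \eqref{m1}, some $k\in[n,2n]$ satisfies $\hE[V_k^{-1/2}(\fp_k/V_k)^2]\le Cn^{-1-d/4}$. For $M\ge1$, the Cauchy--Schwarz and Markov inequalities give
\[
\hE\big[\fp_k/V_k\,;\,V_k\le Mn^{d/2}\big]\le CM^{1/4}n^{-1/2},\qquad\hP(V_k>Mn^{d/2})\le CM^{-2/d}.
\]
Put $\theta:=(1+|z|)/\sqrt n$. Since $m_S\le2|S|$, we may assume $\theta\le1$, and \eqref{trans} gives
\[
\hE[m_{S_k}(z)/V_k]\le C\theta M^{1/4}+CM^{-2/d}.
\]
The choice $M=\theta^{-4d/(d+8)}$ makes this $C\theta^\alpha$. Finally $\hE[m_{S_k}(z)/V_k]=\EE|S_k\sd(S_k+z)|/V_0$ is non-increasing in $k$, by Lemma \ref{disc}(1). So the bound holds at all times after $2n$, which proves \eqref{m3}.
\end{proof}

\begin{proposition}\label{tight}
For bounded $S_0$ of positive volume, the laws of $n^{-1/2}S_n$ under $\hP$ are tight in $\cS$.
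\end{proposition}

\begin{proof}
Let $A_n:=n^{-1/2}S_n$. By \eqref{m1} and \eqref{m2}, the variables $|A_n|$, $|A_n|^{-1}$ and $\int_{A_n}|x|^2$ are bounded in probability. Let $\chi_\delta$ be a smooth probability density supported in $B(0,\delta)$. By \eqref{m3}, for large $n$,
\[
\hE\big[\|\un_{A_n}-\chi_\delta*\un_{A_n}\|_{L^1}/|A_n|\big]\le C(\delta+n^{-1/2})^\alpha .
\]
For fixed $\delta$ and $M$, the functions $\chi_\delta*\un_A$ with $\int_A(1+|x|^2)\le M$ form a relatively compact subset of $L^1$. So for each $\eta>0$, the $\eta$-neighborhood of some compact subset of $L^1$ contains $\un_{A_n}$ with probability at least $1-\eta$, for all large $n$. This implies tightness in the Polish space $L^1$. The bound on $|A_n|^{-1}$ gives tightness in $\cS$.
\end{proof}

Now let $A\in\cS$ be contained in $B(0,r)$. Approximate $A/\ep$ by admissible sets $S_0$, and apply Theorem \ref{T1} and Fatou's lemma to \eqref{m1} and \eqref{m2}. We get
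\begin{equation}\label{mD}
\hE|D_t|^{-1/2}\le Ct^{-d/4},\qquad\hE|D_t|^{2/d}\le Ct\qquad\text{for }t\ge t_0:=C(1+r^2).
\end{equation}

\begin{lemma}\label{return}
There is $C_0$ such that the family
\[
\cB:=\{A\in\cS:\ A\subset[-C_0,C_0]^d,\ |A|\ge1/C_0\}
\]
satisfies $\liminf_{t\to\infty}\hP(t^{-1/2}D_t\in\cB)\ge1/2$ for every bounded initial set in $\cS$.
\end{lemma}

\begin{proof}
The volume is controlled by \eqref{mD}. By \eqref{half}, it remains to control $W_t(H(\nu))$ under $\hP$ for $\nu=\pm e_i$.

For $s\ge t_0$ put $Y:=s^{-1/2}|W_{2s}(H(\nu))-W_s(H(\nu))|$. By \eqref{mD} and Jensen's inequality, $\hE\log(|D_{2s}|/|D_s|)\le C$. Under $\PP$, the variable $Y$ is the modulus of a Gaussian variable independent of $\cF_s$. So, by Jensen's inequality again,
\[
\hE Y-\hE\log\frac{|D_{2s}|}{|D_s|}\le\log\hE\Big[e^Y\frac{|D_s|}{|D_{2s}|}\Big]\le\log\frac{\EE[e^Y|D_s|]}{|A|}=\log\EE e^Y\le C .
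\]
Sum over $s=t/2,t/4,\dots$, down to a time $t_1\in[t_0,2t_0)$. We get
\[
\hE|W_t(H(\nu))-W_{t_1}(H(\nu))|\le C\sqrt t .
\]
The supremum of $|W_s(H(\nu))|$ over $s\le2t_0$ is a.s.\ finite, hence negligible with respect to $\sqrt t$. Markov's inequality concludes, with $C_0$ independent of the initial set.
\end{proof}

\subsection{Inflating a set with the noise}

Let $g:=\un_{(0,1/2)}-\un_{(1/2,1)}\in\fh$. The function
\[
N(p):=\langle g,H(p)\rangle=\min_{a\in\RR}\EE|p\cdot X-a|
\]
is a norm on $\RR^d$. It is thus the support function of a symmetric convex body
\[
K:=\{k:\ k\cdot p\le N(p)\text{ for all }p\}.
\]
For $L>0$ put $W'_t:=W_t+Ltg$. By the Cameron--Martin theorem, $W'$ is a cylindrical Wiener process on $[0,1]$ under a probability $\PP'$ equivalent to $\PP$. Let $D$ and $D'$ be the flows started from the same set and driven by $W$ and $W'$.

\begin{lemma}\label{inflate}
For each $k\in LK$, a.s.\ $D_1+k\subset D_1'$ up to a null set.
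\end{lemma}

\begin{proof}
Let $u$ and $w$ be the solutions driven by $W$ and $W'$, with the same initial value in $H^1$. The function $v_t:=u_t(\cdot-tk)$ satisfies
\[
dv=(\cL v+f)\,dt+\langle H(-\nabla v),dW'\rangle,\qquad f:=k\cdot(-\nabla v)-LN(-\nabla v)\le0 .
\]
Apply It\^o's formula for the positive part to $v-w$, under $\PP'$. By \eqref{Hlip}, $\|(v_t-w_t)^+\|_2^2$ is a local supermartingale. It is nonnegative and starts from $0$, so $v_1\le w_1$. This inequality extends to initial values in $L^2$ by continuity.
\end{proof}

From now on we use on $\cS$ the Jaccard distance
\[
J(A,A'):=\frac{|A\sd A'|}{|A\cup A'|}.
\]
It is complete, induces the same topology, and is invariant under dilations. Let $Q_t$ be the transition kernel of the volume-biased flow.

\begin{proposition}\label{small}
For each $\eta\in(0,1/2)$ there are $K_\eta\in\cS$ and $p_\eta>0$ such that
\[
Q_1\big(A,\{J(\cdot,K_\eta)\le\eta\}\big)\ge p_\eta\qquad\text{for all }A\in\cB .
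\]
\end{proposition}

\begin{proof}
Put $\kappa:=\eta/(2d)$. Choose a finite set $\mathcal V$ of unit vectors, containing the $\pm e_i$, such that
\[
\{x:\ x\cdot\nu\le N(\nu)\text{ for all }\nu\in\mathcal V\}\subset(1+\kappa)K .
\]
All the constants below are uniform in $A\in\cB$. We have $\EE|D_1|=|A|\ge1/C_0$, and $\EE|D_1|^2\le C$ by \eqref{half}. So $\PP(|D_1|>0)\ge c$. For $M$ large enough, the event
\[
E:=\{|D_1|>0\}\cap\{|W_1(H(\nu))|\le M\text{ for all }\nu\in\mathcal V\}
\]
has probability at least $c/2$.

By \eqref{half}, applied to $D$ and to $D'$, there is $M'$ independent of $L$ such that, on $E$,
\[
D_1\subset M'K,\qquad D_1'\subset(1+\kappa)(L+M')K .
\]
By Lemma \ref{inflate} and Fubini's theorem, $D_1'$ contains $x+LK$ up to a null set, for a.e.\ $x\in D_1$. On $E$ it therefore contains $(L-M')K$. Fix $L$ so large that these two inclusions force $J(D_1',LK)\le\eta$, and put $K_\eta:=LK$.

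By the Cauchy--Schwarz inequality, $\PP'(E)\ge e^{-L^2}\PP(E)^2$. Under $\PP'$, the process $D'$ is a quantile flow. Hence $\PP(J(D_1,K_\eta)\le\eta)$ is bounded below. On this event $|D_1|\ge|K_\eta|/2$, while $|A|\le(2C_0)^d$. So its $\hP$-probability is bounded below as well.
\end{proof}

\subsection{Loss of memory}

For probability measures on $\cS$, let $\|\lambda-\lambda'\|_\BL$ be the supremum of $|\lambda(F)-\lambda'(F)|$ over the functions $F$ with $|F|\le1$ which are $1$-Lipschitz for $J$. This distance metrizes the weak convergence and is invariant under dilations.

\begin{lemma}\label{equi}
For all $t\ge0$, $\|Q_t(A,\cdot)-Q_t(A',\cdot)\|_\BL\le6\,J(A,A')$.
\end{lemma}

\begin{proof}
Let $F$ be as above, and put $G(A):=|A|F(A)$ and $G(\emptyset):=0$. Then $|G(A)|\le|A|$ and $|G(A)-G(A')|\le2|A\sd A'|$. Moreover $Q_tF(A)=\EE G(D_t)/|A|$. Assume $|A|\ge|A'|$. By \eqref{contr},
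\[
|Q_tF(A)-Q_tF(A')|\le\frac{2|A\sd A'|}{|A|}+|A'|\Big(\frac1{|A'|}-\frac1{|A|}\Big)\le\frac{3|A\sd A'|}{|A|},
\]
and $|A\cup A'|\le2|A|$.
\end{proof}

\begin{proposition}\label{memory}
As $t\to\infty$, $\|Q_t(A,\cdot)-Q_t(A',\cdot)\|_\BL\to0$, uniformly for $A,A'$ in compact subsets of $\cS$.
\end{proposition}

\begin{proof}
For probability measures $\lambda,\lambda'$ carried by the bounded sets, put
\[
\delta(\lambda,\lambda'):=\limsup_{t\to\infty}\|\lambda Q_t-\lambda'Q_t\|_\BL ,
\]
and let $\delta^*\le2$ be the supremum over all such pairs.

Fix $\eta$ and a pair $\lambda,\lambda'$. By Lemma \ref{return} and Fatou's lemma, for some large $t$ both $\lambda Q_t$ and $\lambda'Q_t$ give mass at least $1/3$ to $\sqrt t\,\cB$. By Proposition \ref{small} and scaling, both $\lambda Q_{2t}$ and $\lambda'Q_{2t}$ give mass at least $q:=p_\eta/3$ to the ball $O$ of $J$-radius $\eta$ centered at $\sqrt t\,K_\eta$. So we can write
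\[
\lambda Q_{2t}=q\beta+(1-q)\gamma,\qquad\lambda'Q_{2t}=q\beta'+(1-q)\gamma',
\]
where $\beta,\beta',\gamma,\gamma'$ are probability measures carried by the bounded sets, and $\beta,\beta'$ are carried by $O$. By Lemma \ref{equi}, $\delta(\beta,\beta')\le12\eta$. Hence
\[
\delta(\lambda,\lambda')\le12\eta\,q+(1-q)\,\delta^* .
\]
The number $q$ does not depend on the pair. Taking the supremum gives $\delta^*\le12\eta$, and so $\delta^*=0$.

Bounded sets are dense in $\cS$. Lemma \ref{equi} extends the convergence to all $A,A'$ and makes it uniform on compact sets.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

For a law $\lambda$ on $\cS$ and $a>0$, denote by $a\cdot\lambda$ its image under the dilation of ratio $a$. Let $\mathcal N$ be the set of limit points of the laws of $n^{-1/2}S_n$ under $\hP$. By Proposition \ref{tight}, it is nonempty and tight.

Let $\lambda\in\mathcal N$ be the limit along a sequence $(n_j)$, and fix $s\in(0,1)$. Along a subsequence, the laws at the times $\lfloor sn_j\rfloor$ converge to some $\lambda_s\in\mathcal N$. Theorem \ref{T1} holds along every convergent sequence of initial sets, hence also for random initial sets converging in law. By the Markov property, $\lambda=(\sqrt s\cdot\lambda_s)Q_{1-s}$. Let $A\in\cS$ be arbitrary. By scaling,
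\begin{equation}\label{entr}
\|\lambda-Q_{1-s}(\sqrt sA,\cdot)\|_\BL\le\int\|Q_{(1-s)/s}(A',\cdot)-Q_{(1-s)/s}(A,\cdot)\|_\BL\,\lambda_s(dA').
\end{equation}
The right-hand side tends to $0$ as $s\to0$, by Proposition \ref{memory} and the tightness of $\mathcal N$. Therefore $\lambda$ depends neither on $(n_j)$ nor on $S_0$. After one more scaling,
\[
\lambda=\lim_{\ep\to0}Q_1(\ep A,\cdot)\qquad\text{for every }A\in\cS .
\]

So at each time $t>0$, the laws of $\ep S_{\lfloor t/\ep^2\rfloor}$ and of $\ep D_{t/\ep^2}$ converge to $\sqrt t\cdot\lambda$. By Lemma \ref{equi}, $(\sqrt s\cdot\lambda)Q_{t-s}=\sqrt t\cdot\lambda$ for $s<t$. This entrance law defines a continuous self-similar Markov process $Z$. The convergence of the processes on each interval $[s,T]$ follows from the convergence at time $s$, by Theorem \ref{T1} for $S$ and by the continuity of the solution map for $D$.

Finally, if $\lambda'$ is the law at time $1$ of another self-similar process with transitions $Q_t$, then \eqref{entr} holds with $\lambda'$ in place of both $\lambda$ and $\lambda_s$. Hence $\lambda'=\lambda$. \hfill$\square$

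\section{Isotropic steps and the SRCF}

This section proves Theorem \ref{T3}. We have $H(p)=|p|H(e_1)$ and $\|H(e_1)\|_\fh^2=2$. This gives \eqref{iso}, with $B:=W(H(e_1))/\sqrt2$. All isotropic steps with $\Sigma=2\,\mathrm{Id}$ have the same quantile flow, so we may assume that $X$ is Gaussian.

\subsection{Agreement with the classical flow}

Let $(G_t)_{t<\tau}$ be the smooth bounded domains given by the SCF driven by $B$, with $G_0=A$, and let $\sigma_t$ be the surface measure of $\partial G_t$. We only use the following formula from \cite[Section 2]{ACM2}, where time runs twice as slowly: for smooth $\varphi$,
\begin{equation}\label{class}
d\int_{G_t}\varphi=\Big(\int_{G_t}\Delta\varphi\Big)dt+\sqrt2\,\sigma_t(\varphi)\,dB_t .
\end{equation}
With $\chi_\delta$ as before, the function $w:=\chi_\delta*\un_{G_t}$ therefore satisfies
\[
dw=\Delta w\,dt+\sqrt2\,(\chi_\delta*\sigma_t)\,dB_t,\qquad|\nabla w|\le\chi_\delta*\sigma_t .
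\]
Let $u$ solve \eqref{iso} with $u_0\in H^1$. By the polarized form of \eqref{Ito}, the drift of $(w,u)$ is
\[
2\int\big((\chi_\delta*\sigma_t)\,|\nabla u|-\nabla w\cdot\nabla u\big)\ge0 .
\]
Both $|G_t|$ and $\|u_t\|_2^2$ are local martingales. So $|G_t|-2(w_t,u_t)+\|u_t\|_2^2$ is a local supermartingale on $[0,\tau)$. It is nonnegative, because $|G_t|\ge\|w_t\|_2^2$. Letting $\delta\to0$, Fatou's lemma gives, for bounded stopping times $\tau'<\tau$,
\[
\EE\|\un_{G_{\tau'}}-u_{\tau'}\|_2^2\le\|\un_A-u_0\|_2^2 .
\]
Now let $u_0\to\un_A$. By continuity of the paths, $G_t=D_t$ for all $t<\tau$.

On $[0,\tau)$, Formula \eqref{class} gives $d|D_t|=\sqrt2\,h_t|D_t|\,dB_t$. By Girsanov's theorem, $\sqrt2\,B$ acquires the drift $2h_t$ under $\hP$. This turns the first motion of \eqref{flows} into the second, and proves (1).

\subsection{Convergence to a ball}

By (1), a centered ball remains a centered ball under $\hP$. Its radius $r$ has drift $-(d-1)/r+2d/r=(d+1)/r$ and martingale part $\sqrt2$ times a Brownian motion. This is a Bessel process of dimension $d+2$ run at speed $2$. Letting the initial radius go to $0$ and applying Theorem \ref{T2}, we get (2).

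For (3) we use Aleksandrov reflection, as Chow and Gulliver \cite{CG} did for deterministic flows. Let $x\mapsto\bar x$ be the reflection in a hyperplane which misses $B(0,r)$, and let $F$ be the side which does not contain this ball. We claim that the property
\[
\un_S(x)\le\un_S(\bar x)\quad\text{for all }x\in F,
\]
which holds for $S=A$, is preserved by \eqref{scheme}. Indeed, let $\gamma$ be the Gaussian density of $\ep X$. For $x\in F$,
\[
P_\ep\un_S(\bar x)-P_\ep\un_S(x)=\int_F\big(\gamma(x-y)-\gamma(x-\bar y)\big)\big(\un_S(\bar y)-\un_S(y)\big)\,dy\ge0 .
\]
If $|x|>|y|+2r$, the bisector of $x$ and $y$ is at distance at least $(|x|-|y|)/2>r$ from the origin, and $x$ is on the far side. So $x\in S$ implies $y\in S$. Each discrete set thus lies between two centered balls whose radii differ by $2r$. This property is closed in $\cS_0$, so it passes to $D_t$, for all $t$ by continuity.

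Finally $|D_t|^{-1/2}$ is a $\hP$-supermartingale, whose expectation tends to $0$ by \eqref{mD}. So $|D_t|\to\infty$ a.s., and $r_t\to\infty$. \hfill$\square$

\section{The simple random walk in the plane}

We end with the proof of Theorem \ref{T4}. By Theorem \ref{T2} we may start from $S_0=\{0\}$.

For the lazy walk, one step of \eqref{ESP} picks $j$ uniformly in $\{1,2,3,4\}$. It then either adds the sites with at least $j$ neighbors in the set, or removes those with at least $j$ neighbors outside. Consider the lattice octagons
\[
O(a,s):=\{y\in\ZZ^2:\ |y|_\infty\le a,\ |y|_1\le s\},\qquad a,s\in\ZZ .
\]
A nonempty one can be written with $0\le a\le s\le2a$. For such parameters, counting neighbors gives the following moves.
\begin{itemize}
\item Addition gives $O(a+1,s+1)$ for $j=1$ and $O(a,s+1)$ for $j=2$. It does nothing for $j\ge3$.
\item Removal gives $O(a-1,s-1)$ for $j=1$ and $O(a,s-1)$ for $j=2$.
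\item Removal with $j=3$ gives $O(a-1,s)$ if $s=a$, and does nothing otherwise. With $j=4$ it only deletes $O(0,0)$.
\end{itemize}
So $S_n$ is always a lattice octagon. In the limit, $Z_1=\{|y|_\infty\le a,\ |y|_1\le a+b\}$ for some random $0\le b\le a$, and its area is $2(a^2+2ab-b^2)$.

By \eqref{link} and the central limit theorem,
\[
\EE\big[\un_{Z_1}(x,y)/|Z_1|\big]=\gamma(x,y):=\tfrac2\pi\,e^{-2(x^2+y^2)}\quad\text{a.e.}
\]
Let $\mathfrak n$ be the law of $(a,b)$ divided by the area. For $0<y<x$, the last identity reads
\[
\mathfrak n(a\ge x,\ a+b\ge x+y)=\gamma(x,y).
\]
Differentiate once in each of the variables $x$ and $x+y$. On $\{0<b<a\}$, the measure $\mathfrak n$ has density
\[
(\partial_1-\partial_2)\partial_2\gamma(a,b)=\big(4+16\,b(a-b)\big)\,\gamma(a,b).
\]
Multiplying by the area gives \eqref{oct}.

It remains to exclude mass on the two edges of the wedge. Use polar coordinates $(r,\theta)$ with $0<\theta<\pi/4$, and put $f:=\cos2\theta+\sin2\theta$. Then $\int f\,d\theta=1$ and $\int f^2d\theta=\pi/4+1/2$. The integral of \eqref{oct} is
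\[
\frac{16}\pi\iint r^3f\,\big(1+2r^2(f-1)\big)e^{-2r^2}dr\,d\theta=\frac{16}\pi\Big(\frac18+\frac14\Big(\frac\pi4-\frac12\Big)\Big)=1 .
\]
So \eqref{oct} accounts for the whole law. \hfill$\square$

\begin{Remark}
The following formal computation, which is not used above, explains the flat sides. When $X$ has finite support, $H(p)(s)=p\cdot x_s$ locally around a generic $p$, where $s\mapsto x_s$ has the law of $X$. The It\^o--Stratonovich correction in \eqref{SPDE} is then $\frac12\int_0^1\nabla^2u(x_s,x_s)\,ds=\cL u$, so the Stratonovich form of the equation has no curvature term. In \eqref{iso} the correction only cancels the second derivative in the normal direction, and what remains is the mean curvature.
\end{Remark}

\end{document}
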